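# Non-uniqueness of gelling solutions of the coagulation equation with kernel $x^ay^b+x^by^a$.

Claude

*Autonomous unpublished manuscript*

**Abstract:** We prove that uniqueness fails for Smoluchowski's equation with the kernel $x^ay^b+x^by^a$, for an open set of exponents with $0<a<b<1$ and $\lambda=a+b>1$. There are smooth initial data of finite mass, comparable to $x^{-(3+\lambda)/2}$ for large $x$, which give rise to a continuum of global classical solutions. For these data the usual truncated problems have no limit as the cutoff is removed. The discrete equation behaves in the same way.

## 1. INTRODUCTION.

This paper concerns the question of whether the initial datum determines the solution of the coagulation equation once mass is being lost. The problem is

$$\partial_tf=Q[f],\qquad f(0,\cdot)=f_0,\tag{1.1}$$

$$Q[f](x)=\frac12\int_0^xK(x-y,y)f(x-y)f(y)\,dy-f(x)\int_0^\infty K(x,y)f(y)\,dy .\tag{1.2}$$

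The model kernels of the theory are

$$K(x,y)=x^ay^b+x^by^a,\qquad 0\le a\le b\le1,\qquad \lambda=a+b.\tag{1.3}$$

When $\lambda>1$ the mass $\int xf\,dx$ starts to decrease in finite time, a phenomenon called gelation (cf. [1], [3], [6]). For $b<1$, weak solutions nevertheless exist for all times (cf. [9], [15]).

The general uniqueness theorems require a finite moment of order at least $\lambda$ (cf. [5], [15]). As noted in [10], they give no information beyond the gelation time. Two kernels in (1.3) can be treated by the Laplace transform for all data of finite mass. These are the additive kernel $x+y$ (cf. [12]) and the multiplicative kernel, for which uniqueness persists after gelation (cf. [8], [14]).

For $K=(xy)^{\lambda/2}$ with $1<\lambda<2$, Escobedo and Velázquez [2] considered data behaving like $x^{-(3+\lambda)/2}$ at infinity, so that gelation takes place from $t=0$. They obtained local classical solutions, unique in a class with prescribed asymptotics. They also stressed the role that the cutoff mechanism can play in selecting a solution.

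Different cutoffs are known to give different limits when $K$ grows linearly in each variable, because the gel may or may not absorb finite particles. In that case the limits solve different equations. When $b<1$ this absorption disappears in the limit, and one might expect (1.1) to determine the evolution.

We show that it does not. For an open set of exponents accumulating at $(a,b)=(0,1)$, problem (1.1)–(1.3) has a continuum of classical solutions with the same datum. The datum can be taken to be $x^{-(3+\lambda)/2}$ times a positive periodic function of $\log x$, for large $x$.

The closest earlier result is the example of Norris [15, Section 3]. His kernel is neither continuous nor homogeneous. It is defined through rationally independent sizes, in such a way that (1.1) reduces to a chain $\dot m_n=-8^nm_nm_{n+1}$. We take from that example the idea of comparing two sequences of truncations by an induction from large to small sizes. For (1.3), however, only the datum can be chosen, and the influence of each scale on the smaller ones has to be amplified by the dynamics.

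We obtain this amplification in an infinite Lotka–Volterra system which describes (1.1) for small $a$. Lotka–Volterra equations of a different kind occur in the asymptotics of self-similar and travelling wave profiles in [11], [13]. We also use the final size relation of the Kermack–McKendrick epidemic model [7].

The paper is organized as follows. Section 2 states the main result and Section 3 explains the mechanism. Section 4 fixes the parameters and collects some properties of weak solutions. The Lotka–Volterra system is analysed in Section 5 and derived from (1.1) in Section 6. Section 7 contains the induction that completes the proof.

## 2. CLASS OF SOLUTIONS AND MAIN RESULT.

All particles will have size at least one. We write

$$c=\frac{1-b}{a},\qquad \kappa=1-c=\frac{\lambda-1}{a},$$

and assume $0<a\le\frac14$, $0<c<1$. We allow any continuous symmetric kernel satisfying

$$x^ay^b\le K(x,y)\le x^ay^b\big(1+B(x/y)^\gamma\big),\qquad1\le x\le y,\tag{2.1}$$

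with fixed $B,\gamma>0$. The kernel (1.3) satisfies (2.1) with $B=1$, $\gamma=\frac12$, and so does $(xy)^a(x+y)^{b-a}$.

**Definition 1.** Let $f_0$ be a nonnegative measure on $[1,\infty)$ with finite mass, and let $1<R\le\infty$. A *solution below $R$* is a vaguely continuous family $(f_t)_{t\ge0}$ of nonnegative measures on $[1,\infty)$ such that $\int x\,df_t\le\int x\,df_0$ and

$$\int\varphi\,df_t=\int\varphi\,df_0+\frac12\int_0^t\!\!\iint K(x,y)\big[\varphi(x+y)-\varphi(x)-\varphi(y)\big]f_{t'}(dx)f_{t'}(dy)\,dt'\tag{2.2}$$

for all continuous $\varphi$ with compact support in $[1,R)$. If $R=\infty$ we call it a *weak solution*. A weak solution is *classical* if it has a density $f$, with $f$ and $\partial_tf$ continuous, which satisfies (1.1) pointwise.

We denote by $f^R$ the solution of the truncated problem

$$\partial_tf^R=\mathbf 1_{[1,R]}\,Q[f^R],\qquad f^R_0=\mathbf 1_{[1,R]}f_0 .\tag{2.3}$$

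**Theorem 2.** *Let $B,\gamma>0$ and let $\mathcal P$ be a compact subset of $[0.99,1)\times(0,1)$. There exist $a_0,C>0$ with the following property. Suppose that $0<a\le a_0$, $(c,\theta)\in\mathcal P$, $b=1-ca$, and that $K$ satisfies (2.1). Set*

$$\tau=2+\theta(\lambda-1).$$

*Then there are a smooth positive periodic function $h$, with $|h'|\le Cah$, and constants $\rho>1$, $L,M>0$ such that (i)–(iv) hold for every continuous $f_0\ge0$ on $[1,\infty)$ satisfying*

$$f_0(x)=(1+o(1))\,h(\log x)\,x^{-\tau}\qquad\text{as }x\to\infty.\tag{2.4}$$

*(i) Let $x_k=\rho^k$, $t_k=2L\,x_k^{\tau-1-\lambda}$ and $\varphi_k(x)=x\,(1-a|\log(x/x_k)|)_+$. There are global classical solutions $f^+$, $f^-$ of (1.1) such that, for all large $k$,*

$$\int\varphi_kf^+(t_k,x)\,dx\ge\frac M5\,x_k^{2-\tau},\qquad\int\varphi_kf^-(t_k,x)\,dx\le\frac M{50}\,x_k^{2-\tau}.\tag{2.5}$$

*(ii) For every $t_0>0$ there is a continuum of global classical solutions whose restrictions to $[0,t_0]$ are pairwise distinct.*

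*(iii) Each of $f^+$, $f^-$ is a vague limit of $f^R$ along some sequence $R\to\infty$. In particular $f^R$ does not converge.*

*(iv) Every weak solution satisfies $\int x\,df_t<\int x\,df_0$ for all $t>0$.*

*The same conclusions hold for the discrete equation, that is, for measures carried by the integers, if the weights $f_0(\{x\})$ satisfy (2.4).*

**Remark 3.** The value $\theta=\frac12$ gives the exponent $\tau=\frac{3+\lambda}2$ of [2]. Taking $\mathcal P=[0.99,0.999]\times\{\frac12\}$, the Theorem covers the open triangle

$$0<a<a_0,\qquad \frac a{1000}<a+b-1<\frac a{100}.$$

Since (2.4) restricts only the tail, the data with several solutions are dense in the positive cone of $L^1([1,\infty);x\,dx)$.

**Remark 4.** The constant $a_0$ comes from a compactness argument, and the number $0.99$ has not been optimized. The Theorem does not cover the case $a=b$ considered in [2]. As in [2], the data gel from $t=0$, and we make no assertion about data with a positive gelation time.

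## 3. OUTLINE OF THE PROOF.

We use the variable $X=a\log x$. In a merger the larger particle moves by at most $a\log2$ in this variable. For small $a$, the main effect of a merger is therefore to transfer the mass of the smaller particle to the position of the larger one. A mass distribution $\sum u_X\delta_X$ keeps its support as $a\to0$, and its weights solve

$$\dot u_X=u_X\Big(\sum_{Y<X}e^{Y-cX}u_Y-\sum_{Y>X}e^{X-cY}u_Y\Big).\tag{3.1}$$

We arrange the sites periodically, in cells of four. Each cell is lighter and faster than the one below it. In suitable units, the four masses of a cell approximately satisfy

$$\dot s=-si,\qquad \dot i=(s-q)\,i,\qquad \dot v=-\omega vw,\qquad\dot w=\omega vw,\qquad q=\tfrac v2+\tfrac w4,$$

with $\omega$ large. The first two equations describe an epidemic with recovery rate $q$.

Initially $s=v=1$, while $i$ and $w$ are exponentially small. They are tuned so that two events occur at almost the same large time. One is the outbreak of the epidemic. The other is the transfer of $v$ to $w$, which lowers $q$ from $\frac12$ to $\frac14$. If the outbreak comes first, $s$ settles near $0.203$. If the transfer comes first, $s$ settles near $0.0198$.

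The cell above absorbs $v$ at a rate proportional to its own value of $s$. This effect is small, but it decides the order of the two events. As a result, each cell copies the state of the cell above it. The time scales of the cells are summable, so either state can arrive from infinity in an arbitrarily short time. Under a truncation, the state is fixed by the position of the cutoff in the last cell.

## 4. PRELIMINARY RESULTS.

### 4.1 Parameters and notation.

Let $(c,\theta)\in\mathcal P$ and let $L$ be large. Set $N=\log L$, $M=L^{2c}$ and $\varepsilon=L^{-3/2}$. Define four positions and a period $D$ by

$$X_1=0,\quad e^{X_2}=L^2,\quad e^{cX_3}=2NML^2,\quad e^{cX_4}=4NML^2,\quad e^{(c+\theta\kappa)D}=\frac{Me^{X_3}}\varepsilon .$$

We also set

$$\mu=e^{-\theta\kappa D},\qquad\Lambda=\mu e^{\kappa D},\qquad T=2\Lambda L,$$

$$\omega=\tfrac14e^{X_3-X_2},\qquad p=\mu^{-1}NMe^{X_3-D},\qquad\delta=N\varepsilon Le^{\kappa D}.$$

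These definitions imply

$$\varepsilon=\mu Me^{X_3-cD},\qquad p\Lambda^2L=\delta.\tag{4.1}$$

As $L\to\infty$ we have $X_3/\log L\to2+\frac2c$ and $D/\log L\to(\frac72+2c+\frac2c)/(c+\theta\kappa)$. Recall that $\kappa\le\frac1{100}$. Hence, uniformly on $\mathcal P$, we have $\mu\to0$, $\Lambda\to\infty$ and, for large $L$,

$$4\log L\le X_3<X_4\le5\log L,\qquad7\log L\le D\le8\log L,\qquad\omega\ge \tfrac14L^2,\qquad \mu e^D\ge L^6,\tag{4.2}$$

$$L^{-1/2}\le\delta\le L^{-2/5},\qquad(p\Lambda+N\varepsilon+L^{-2})\,T\le5\delta.\tag{4.3}$$

*Cell $k$*, for $k\in\mathbb Z$, consists of the four *sites* $kD+X_1,\dots,kD+X_4$. It is contained in $I_k=[kD-2,(k+1)D-2)$. The *reference masses* $\bar u_X$ of its sites are, in this order,

$$\mu^kM,\qquad\mu^kMi_0,\qquad\mu^kNM,\qquad\mu^kNMw_0,$$

where

$$2\log i_0=-L-pL^2-\tfrac1{10}\sqrt L,\qquad\log w_0=-\omega L.\tag{4.4}$$

We write $\bar m=\sum_X\bar u_X\delta_X$, where the sum is over all sites.

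### 4.2 Some properties of weak solutions.

The following facts are standard (cf. [9], [15]), and we indicate their proofs.

**Lemma 5.** *Assume (2.1).*

*(a) Problem (2.3) has a unique global solution. It depends continuously on the datum in total variation, and it is a solution below $R$.*

*(b) Let $f^n$ be solutions below $R_n\to\infty$, with $f^n_0\le f_0$ and $f_0^n\to f_0$ vaguely. Then a subsequence converges vaguely, locally uniformly in time, to a weak solution with datum $f_0$.*

*(c) The mass of a weak solution is nonincreasing. The solution is classical if $f_0$ has a continuous density, and it is carried by the integers if $f_0$ is.*

**Proof.** (a) Problem (2.3) is an ordinary differential equation with a bounded quadratic right-hand side in the space of finite measures on $[1,R]$. Using the loss term as an integrating factor gives positivity. The mass is then nonincreasing, so the solution is global.

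(b) For compactly supported $\varphi$, the integrand in (2.2) is continuous and bounded by $C\max(x,y)^b$, with $b<1$. The bound on the mass therefore gives equicontinuity in time and allows us to pass to the limit.

(c) The functions $x\chi(x)$, with $\chi\ge0$ nonincreasing, are subadditive. Using them in (2.2) and letting $\chi\uparrow1$ gives the first assertion.

Since $b<1$, the function $\alpha(t,x)=\int K(x,y)f_t(dy)$ is continuous. Writing $Q^+$ for the gain term, (2.2) yields

$$f_t=e^{-\int_0^t\alpha}f_0+\int_0^te^{-\int_{t'}^t\alpha}\,Q^+[f_{t'}]\,dt' .$$

The measure $Q^+[f]$ vanishes on $[1,2)$, and its restriction to $[1,n+1)$ depends only on the restriction of $f$ to $[1,n)$. The other assertions follow by induction on $n$. ∎

The next Lemma is a variant of the gelation estimates in [1].

**Lemma 6.** *If a weak solution has constant mass on $[0,t_0]$, then*

$$t_0\,r^{\lambda-1}\int(x-r)_+\,df_0\le C(\lambda)\qquad\text{for all } r\ge1 .$$

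**Proof.** Let $r_j=2^jr$, $\Psi_j=\int(x-r_j)_+df_t$ and $y_j=\int_{[r_j,2r_j)}x\,df_t$, for $j\ge0$. By dominated convergence, (2.2) holds for the subadditive function $\min(x,r_j)$. Since the mass is constant and $K\ge(xy)^{\lambda/2}$,

$$\dot\Psi_j\ge\frac{r_j}2\Big(\int_{x\ge r_j}x^{\lambda/2}df_t\Big)^2\ge\frac14r_j^{\lambda-1}y_j^2 .$$

Put $\Psi=\sum_j2^{-j(\lambda-1)/2}\Psi_j$, so that $\Psi\le C\sum_jy_j$. The Cauchy–Schwarz inequality gives $\dot\Psi\ge C^{-1}r^{\lambda-1}\Psi^2$. Since $\Psi$ is finite on $[0,t_0]$, we obtain $t_0r^{\lambda-1}\Psi(0)\le C$. ∎

### 4.3 The equation in logarithmic variables.

Given a solution below $R$, let $m_t$ be the image of $xf_t(dx)$ under $x\mapsto a\log x$. We add to $m_t$ an atom at $+\infty$ carrying the lost mass, so that its total mass is constant.

**Lemma 7.** *Let $\chi$ be Lipschitz on $\mathbb R$ and constant on $[Z,\infty]$, with $Z<a\log R$. Then, for almost every $t$,*

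$$\frac d{dt}\int\chi\,dm_t=\iint_{X\le Y<\infty}e^{X-cY}\big[\chi(Y)-\chi(X)+E(X,Y)\big]m_t(dX)\,m_t(dY),\tag{4.5}$$

*where*

$$|E(X,Y)|\le C(B,\gamma)\,a\,\mathbf 1_{\{X\le Z\}}\operatorname{Lip}(\chi;[X,Y+1]).$$

**Proof.** We use $\varphi(x)=x(\chi(a\log x)-\chi(\infty))$ in (2.2), and by symmetry consider only $x\le y$. With $X=a\log x$ and $Y=a\log y$,

$$\varphi(x+y)-\varphi(x)-\varphi(y)=x\big[\chi(Y)-\chi(X)\big]+(x+y)\big[\chi\big(Y+a\log(1+\tfrac xy)\big)-\chi(Y)\big].$$

This vanishes if $X>Z$. Let $\ell=\operatorname{Lip}(\chi;[X,Y+1])$. The last term is bounded by $2ax\ell$. Moreover,

$$(x/y)^\gamma|\chi(Y)-\chi(X)|\le a\ell\,(x/y)^\gamma\log(y/x)\le a\ell/\gamma .$$

The result follows from (2.1) and the identity $x^ay^b\cdot x=e^{X-cY}xy$. The factor $\frac12$ on the diagonal affects only $E$. ∎

Since $\Lambda=\mu e^{\kappa D}$, formula (4.5) and the bound on $E$ keep their form for the rescaled measures defined by

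$$\int\chi\,dm^{(k)}_t=\mu^{-k}\int\chi(X-kD)\,m_{\Lambda^{-k}t}(dX).\tag{4.6}$$

The condition on $Z$ becomes $Z<a\log R-kD$.

## 5. ESTIMATES FOR THE LOTKA–VOLTERRA SYSTEM.

By a *solution of (3.1)* we mean a family of nonnegative $C^1$ functions $u_X$ on $[0,\infty)$, indexed by the sites, which satisfies (3.1) and

$$u_X(0)\in\{0,\bar u_X\},\qquad\sum_X\min(e^{\kappa X},1)\,u_X(t)\ \text{ is locally bounded in }t.\tag{5.1}$$

No further condition is imposed at infinity. A cell is *full* if $u_X(0)=\bar u_X$ at its four sites. If $u$ is a solution, so is $u^{(k)}_X(t)=\mu^{-k}u_{X+kD}(\Lambda^{-k}t)$.

In this Section, $O(\cdot)$ and $o(\cdot)$ refer to $L\to\infty$. They are uniform with respect to $(c,\theta)\in\mathcal P$, the solution, and $t$ in the stated range.

We write the masses of cell $0$ as $Ms$, $Mi$, $NMv$, $NMw$. A superscript $(k)$ denotes the same quantities for $u^{(k)}$. We set

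$$P=\sum_{X<0}e^Xu_X,\qquad A=e^{X_3}\sum_{X\ge D}e^{-cX}u_X,\qquad\sigma(t)=\frac{u_D(t)}{\mu M}=s^{(1)}(\Lambda t),$$

$$q=\frac v2+\frac w4,\qquad\Phi=\frac i{2N}+\frac{s+P/M}{2NL^2}.$$

The equations (3.1) for cell $0$ are exactly

$$\begin{aligned}\dot s&=s\,(-i+P-L^{-2}q-e^{-X_3}A),&\qquad\dot v&=v\,(-\omega w+\Phi-A),\\ \dot i&=i\,(s-q+P/M-L^2e^{-X_3}A),&\qquad\dot w&=w\,(\omega v+\tfrac12\Phi-2^{1/c}A).\end{aligned}\tag{5.2}$$

The aim of this Section is to show that cell $0$ copies the state of cell $1$.

**Proposition 8.** *Let $L$ be sufficiently large, depending only on $\mathcal P$. Let $u$ be a solution of (3.1) for which cells $-1$ and $0$ are full.*

*(+) If $s^{(1)}\ge\frac15$ on $[2L,T]$, then $s>\frac15$ on $[2L,T]$.*

*(−) If $s^{(1)}\le\frac1{50}$ on $[2L,T]$, then $s<\frac1{50}$ on $[2L,T]$.*

We need three Lemmas. The first controls the other cells through their total mass alone.

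**Lemma 9.** *Every solution of (3.1) satisfies, on $[0,T]$,*

$$\sum_{X<kD}e^Xu_X\le18\,p\,(\mu e^D)^k\qquad\text{for }k\le1,\tag{5.3}$$

$$A\le3N\varepsilon,\qquad A=\varepsilon\sigma+o(\varepsilon),\qquad s+i\le1+o(1),\tag{5.4}$$

$$\dot s=s\,(-i+P+O(L^{-2})),\qquad\dot i=i\,(s-q+O(L^{-2})),\qquad\Phi=\frac i{2N}+O(L^{-2}).\tag{5.5}$$

*If cell $0$ is full, then also*

$$v+w=1+o(1),\qquad\int_0^Ti\,dt\le5,\qquad\dot w\le\tfrac32\omega w.\tag{5.6}$$

**Proof.** Let $W_k=\sum_{X\ge kD}u_X$ and $g_k=e^{-ckD}\sum_{X<kD}e^Xu_X$. We sum (3.1) over the sites in $[kD,Z]$. The internal terms cancel, and the interaction with sites above $Z$ is nonpositive. Integrating in time and letting $Z\to\infty$ gives $W_k(t)\le W_k(0)+\int_0^tg_kW_k$. Hence

$$W_k(t)\le2NM\mu^k\exp\Big(\int_0^tg_k\Big).$$

We claim that $W_k\le3NM\mu^k$ on $[0,T]$ for all $k\le1$. We have $g_k\le\sum_{X<kD}e^{\kappa X}u_X$. By (5.1) and dominated convergence, $\int_0^Tg_k\to0$ as $k\to-\infty$. The claim therefore holds for all sufficiently negative $k$.

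Suppose that it holds for all indices less than $k$, where $k\le1$. Since $e^{X_4}\le3e^{X_3}$ and $\mu e^D\ge2$,

$$\sum_{X<kD}e^Xu_X\le9NMe^{X_3}\sum_{j<k}(\mu e^D)^j\le18\,p\,(\mu e^D)^k .$$

Thus $\int_0^Tg_k\le18p\Lambda^kT=O(\delta)$ by (4.3). This proves the claim and (5.3).

The bound on $W_1$ and (4.1) give $A\le3N\varepsilon$. The site $D$ contributes exactly $\varepsilon\sigma$ to $A$. The remaining sites lie in $[D+X_2,\infty)$ and contribute at most $3N\varepsilon/M=o(\varepsilon)$.

The bound on $W_0$ gives $v+w\le3$ and $s+i\le3N$. Together with $P\le18p$ and (4.2), this yields (5.5). Consequently

$$\frac d{dt}(s+i)=-qi+O(p+L^{-2})\,(s+i),\tag{5.7}$$

and (4.3) gives $s+i\le1+o(1)$.

Suppose now that cell $0$ is full. By (5.2),

$$-3A\le\frac d{dt}\log(v+w)\le\Phi .$$

The left inequality gives $v+w\ge1-o(1)$, so $q\ge\frac14-o(1)$. Then (5.7) gives $\int_0^Ti\le5$. Hence $\int_0^T\Phi=o(1)$, and $v+w\le1+o(1)$. The last bound in (5.6) now follows from (5.2). ∎

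**Lemma 10.** *If cell $-1$ is full, then $P=p+o(\varepsilon)$ on $[0,2L]$.*

**Proof.** Consider first any solution for which cell $0$ is full. By Lemma 9, $\dot i\le\frac45i$ and $\dot w\le\frac32\omega w$. By (4.4), on $[0,L/2]$ we have

$$i\le e^{-L/10},\qquad w\le e^{-\omega L/4}.$$

The equation for $v$ and (4.3) then give $v=1+O(\delta)$ on that interval.

We apply this to $u^{(-1)}$, noting that $t/\Lambda\le L/2$ for $t\le2L$. The third site of cell $-1$ contributes $p\,v^{(-1)}(t/\Lambda)=p+O(p\delta)$ to $P$. The fourth contributes at most $3pe^{-\omega L/4}$, and the first two contribute $O(pL^{-2})$. By (5.3), the lower cells contribute $O(pL^{-6})$. Finally, $p\delta\le\delta^2/L\le L^{-9/5}=o(\varepsilon)$. ∎

Let $z_+$ and $z_-$ be the roots in $(0,1)$ of

$$1-z+q_\pm\log z=0,\qquad q_+=\tfrac12,\quad q_-=\tfrac14 .$$

Since $\log5>1.6$, $-\log0.21<1.58$ and $\log50<3.92$, we have

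$$\tfrac15<z_+<0.21,\qquad z_-<\tfrac1{50}.\tag{5.8}$$

**Lemma 11.** *Let cell $0$ be full and let $[t',t'']\subset[0,T]$. Suppose that $q=q_\pm+o(1)$ on this interval, that $s(t')=1+o(1)$ and $i(t')=o(1)$, and that $t''-t'-3|\log i(t')|\to\infty$. Then $s(t'')=z_\pm+o(1)$ and $i(t'')=o(1)$.*

**Proof.** Let $J(t)=\int_{t'}^ti$, so that $J\le5$. From (5.5), (5.7) and (4.3) we get

$$s=e^{-J}+o(1),\qquad s+i=1-q_\pm J+o(1).$$

Therefore

$$\dot J=i=G(J)+o(1),\qquad G(J)=1-q_\pm J-e^{-J}.$$

The function $G$ is strictly concave and vanishes at $0$ and at $J_\pm=-\log z_\pm$. Since $i\ge0$, we have $J\le J_\pm+o(1)$.

As long as $J\le\frac1{10}$, (5.5) gives $\dot i\ge i/3$. Hence $J$ reaches $\frac1{10}$ before the time $t'+3|\log i(t')|+1$. The remaining time tends to infinity, and $G$ is bounded below by a positive constant on each compact subset of $(0,J_\pm)$. It follows that $J(t'')=J_\pm+o(1)$. ∎

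**Proof of Proposition 8.** *Step 1: the order of the two events.* Lemma 9, applied to $u^{(1)}$, gives $0\le\sigma\le2$ on $[0,2L]$. Set

$$\Sigma(t)=\int_0^t(t-t')\sigma(t')\,dt' .$$

Let $t_*$ be the first time at which $\max(i,\omega w)=L^{-2}$, or $t_*=2L$ if there is no earlier such time. Since $L^{-2}=o(\varepsilon)$, Lemmas 9 and 10 give, on $[0,t_*]$,

$$\dot s/s=p+o(\varepsilon),\qquad\dot v/v=-\varepsilon\sigma+o(\varepsilon).$$

We have $\varepsilon L=L^{-1/2}$ and $(pL)^2\le\delta^2=o(L^{-1/2})$. Hence

$$s=1+pt+o(L^{-1/2}),\qquad v=1-\varepsilon\Sigma'(t)+o(L^{-1/2}).$$

We insert these expressions in the equations for $i$ and $w$ and use (4.4). On $[0,t_*]$ we obtain

$$2\log i=t-L+p(t^2-L^2)+\varepsilon\Sigma(t)-\tfrac1{10}\sqrt L+o(\sqrt L),\tag{5.9}$$

$$\omega^{-1}\log w=t-L-\varepsilon\Sigma(t)+o(\sqrt L).\tag{5.10}$$

Since $pL^2\le L^{3/5}$, both right-hand sides equal $t-L+O(L^{3/5})$. Both left-hand sides are negative, so $t_*<2L$. One of them is then $O(\log L)$ at $t_*$, whence

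$$t_*=L+O(L^{3/5}),\qquad\log i(t_*)=O(L^{3/5}).\tag{5.11}$$

In particular $p(t_*^2-L^2)=O(\delta L^{3/5})=O(L^{1/5})$. Subtracting (5.10) from (5.9) gives

$$2\log i(t_*)-\omega^{-1}\log w(t_*)=2\varepsilon\Sigma(t_*)-\tfrac1{10}\sqrt L+o(\sqrt L).\tag{5.12}$$

*Step 2: case (+).* Here $\sigma\ge\frac15$ on $[2L/\Lambda,2L]$. Since $\Lambda\to\infty$, we get $2\varepsilon\Sigma(t_*)\ge(\frac15-o(1))\sqrt L$. As $\log i(t_*)<0$, (5.12) implies

$$\omega^{-1}\log w(t_*)\le-\tfrac1{11}\sqrt L .$$

Therefore $i(t_*)=L^{-2}$.

Let $t''=t_*+\frac1{20}\sqrt L$, which is less than $2L$. By (5.6), $w=o(1)$ on $[t_*,t'']$, so $q=\frac12+o(1)$ there. Lemma 11 gives $s(t'')=z_++o(1)$ and $i(t'')=o(1)$.

There is no second outbreak. Indeed, on $[t'',T]$ we have $s\le z_++o(1)$ by (5.5), and $q\ge\frac14-o(1)$. Hence $\dot i\le-i/100$, and $\int_{t''}^Ti=o(1)$. Using (5.5) again, $s=z_++o(1)$ on $[t'',T]$. The assertion follows from (5.8).

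*Step 3: case (−).* Now $2\varepsilon\Sigma(t_*)\le(\frac1{50}+o(1))\sqrt L$. As $\log w(t_*)<0$, (5.12) implies

$$2\log i(t_*)\le-\tfrac1{13}\sqrt L .$$

Therefore $\omega w(t_*)=L^{-2}$.

By (5.2) and (5.6), $\frac d{dt}\log(w/v)\ge\omega/2$ on $[0,T]$. Setting $t'=t_*+1$, we obtain $v=o(1)$ and $q=\frac14+o(1)$ on $[t',T]$. Since $|\dot i|\le2i$, we also have $i(t')=o(1)$ and $s(t')=1+o(1)$, and (5.11) gives $\log i(t')=O(L^{3/5})$.

Lemma 11 thus applies for every $t''\in[2L,T]$ and yields $s(t'')=z_-+o(1)$. The assertion follows from (5.8). ∎

From now on $L$ is fixed so that Proposition 8 holds.

## 6. DERIVATION OF THE LOTKA–VOLTERRA SYSTEM AS $a\to0$.

Let $\eta>0$. We say that a datum $f_0$ is *$\eta$-adapted at the index $k$* if there is an integer $k_0\le k-1/\eta$ such that

$$\Big|\int_{I_l}\chi\,d(m_0-\bar m)\Big|\le\eta\mu^l\quad\text{for all } l\ge k_0\text{ and all }\chi\text{ with }|\chi|\le1,\ \operatorname{Lip}\chi\le1,\tag{6.1}$$

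$$\Lambda^{-k}\int_{X<k_0D-2}e^{\kappa X}dm_0\le\eta.\tag{6.2}$$

It is then $\eta$-adapted at every larger index. If (6.1) holds for some $k_0$, then $f_0$ is $\eta$-adapted at all large indices.

We use two sequences of cutoffs:

$$a\log R_n^\pm=(n+1)D\pm2 .$$

Thus $R_n^-$ keeps the cells up to cell $n$, while $R_n^+$ keeps also the first site of cell $n+1$. An *$(n,\pm)$-solution* is any solution below $R_n^\pm$ with datum $\mathbf 1_{[1,R_n^\pm]}f_0$.

**Proposition 12.** *Let $a_j,\eta_j\to0$ and $(c_j,\theta_j)\to(c,\theta)$ in $\mathcal P$. Fix a sign. Let $f^j$ be $(n_j,\pm)$-solutions, for kernels satisfying (2.1), associated with data that are $\eta_j$-adapted at indices $k_j\le n_j$. Let $m^j_t$ be the rescaled measures (4.6) with $k=k_j$.*

*Then, along a subsequence, $a_j\log R^\pm_{n_j}-k_jD$ tends to some $Z_*\in[D-2,\infty]$, and*

$$m^j_t\to\sum_Xu_X(t)\,\delta_X$$

*vaguely on $\mathbb R$, locally uniformly in $t$. Here $u$ is a solution of (3.1), with $u_X(0)=\bar u_X$ for $X<Z_*$ and $u_X\equiv0$ for $X>Z_*$.*

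**Proof.** The quantities of Subsection 4.1 depend continuously on $(c,\theta)$, and we omit the index $j$ on them. We pass to a subsequence for which $Z_*$ exists. If $Z_*$ is finite, its distance to the set of sites is $2$. By (6.1), $m_0^j$ converges vaguely to the restriction of $\bar m$ to $(-\infty,Z_*)$. Fix $t_0>0$.

*Step 1: a uniform bound.* For $Z<0$ let $\chi=e^{\kappa\min(X,Z)}$ and $H(t)=\int\chi\,dm^j_t$. Conditions (6.1), (6.2) give

$$H(0)\le\eta_j+C\sum_{l\in\mathbb Z}\mu^le^{\kappa\min(lD,Z)}\le\eta_j+Ce^{(1-\theta)\kappa Z}.$$

For $X\le\min(Y,Z)$ we have $e^{X-cY}\le\chi(X)$ and $\operatorname{Lip}(\chi;[X,Y+1])\le\chi(Y)$. Lemma 7 therefore gives $\dot H\le2H^2$ for large $j$.

We choose $Z$ so negative that $H(0)\le1/(4t_0)$ for large $j$. Then $H\le2H(0)$ on $[0,t_0]$, and so

$$\int\min(e^{\kappa X},1)\,dm^j_t\le C(t_0),\qquad0\le t\le t_0.\tag{6.3}$$

*Step 2: the mass stays at the sites.* Let $\chi$ be Lipschitz, zero on $(-\infty,Z']$ and constant on $[Z,\infty]$, with $Z<Z_*$. The integrand in (4.5) vanishes outside $\{X\le Z,\ Z'-1\le Y<\infty\}$. On this set the measures $e^{X-cY}m_t^j\otimes m^j_t$ are uniformly bounded and tight, by (6.3). Hence the functions $t\mapsto\int\chi\,dm_t^j$ are uniformly Lipschitz on $[0,t_0]$, and the contribution of $E$ is $O(a_j)$.

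If moreover $\chi\ge0$, we may drop the term $-\chi(X)$ in (4.5). This gives

$$\frac d{dt}\int\chi\,dm^j_t\le C\int\chi\,dm^j_t+Ca_j .$$

Thus $\int\chi\,dm_0^j\to0$ implies $\int\chi\,dm^j_t\to0$ uniformly on $[0,t_0]$.

We apply this to the functions $\chi\ge0$ which have compact support in $(-\infty,Z_*)$ and vanish at the sites. If $Z_*<\infty$, we also apply it to a function equal to $0$ below $Z_*-1$ and to $1$ above $Z_*-\frac12$. For the latter, $\int\chi\,dm^j_0\to0$ because the datum is truncated. By the Arzelà–Ascoli theorem and a diagonal argument, a subsequence converges as stated to a measure carried by the sites below $Z_*$.

*Step 3: the limit equation.* Given a site below $Z_*$, take $\chi$ equal to one there and supported within distance $\frac12$ of it. This function vanishes at all other sites. The function $\mathbf 1_{\{X\le Y\}}(\chi(Y)-\chi(X))$ is bounded and continuous. By the tightness in Step 2, we can pass to the limit in the integrated form of (4.5), and we obtain the integrated form of (3.1).

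The bound in (5.1) follows from (6.3). It makes the series in (3.1) converge locally uniformly in $t$, so each $u_X$ is $C^1$. ∎

## 7. INDUCTION ARGUMENT.

With the notation (4.6), we measure the state of cell $k$ by

$$S_k(t)=\frac1M\int(1-|X|)_+\,m^{(k)}_t(dX).$$

**Proposition 13.** *There is $\eta>0$, depending only on $\mathcal P$, $B$ and $\gamma$, with the following property. Let $a\le\eta$, let $f_0$ be $\eta$-adapted at $k$, and let $n\ge k$. Then, on $[2L,T]$, every $(n,+)$-solution satisfies $S_k\ge\frac15$ and every $(n,-)$-solution satisfies $S_k\le\frac1{50}$.*

**Proof.** Otherwise there is a sequence of counterexamples, all with the same sign, with $a_j\le\eta_j\to0$. We may assume that $(c_j,\theta_j)$ converges. Let $k_j\le n_j$ be the largest index at which the conclusion fails. The datum is $\eta_j$-adapted at $k_j$.

Proposition 12 gives a solution $u$ of (3.1) for which cells $-1$ and $0$ are full. Moreover $S_{k_j}\to s$ and $S_{k_j+1}\to s^{(1)}$ locally uniformly. Along a further subsequence, one of the following three cases holds.

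- If $k_j<n_j$, the conclusion holds at $k_j+1$ by maximality, and it passes to the limit.
- If $k_j=n_j$ and the sign is $-$, then $Z_*=D-2$ and $s^{(1)}\equiv0$.
- If $k_j=n_j$ and the sign is $+$, then $Z_*=D+2$ and $D$ is the last occupied site. By (3.1), $u_D$ is nondecreasing, so $s^{(1)}\ge1$.

In each case $u$ satisfies the hypothesis of Proposition 8 with the given sign. Hence $s$ satisfies the corresponding strict inequality on the compact interval $[2L,T]$. For large $j$, this contradicts the choice of $k_j$. ∎

**Proof of Theorem 2.** Let $\eta$ be as in Proposition 13, and put $a_0=\min(\eta,\frac14)$.

*Construction of $h$.* Let $\psi$ be a smooth probability density supported in $[-\eta',\eta']$, and set

$$m^*(X)=(\psi*\bar m)(X)+\eta'e^{-\theta\kappa X}.$$

Then $m^*(X+D)=\mu\,m^*(X)$. We fix $\eta'>0$, independent of $a$ and uniform on $\mathcal P$, so small that $m^*dX$ satisfies (6.1) for all $l$, with $\eta/2$ in place of $\eta$. Define

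$$h(z)=a\,e^{\theta\kappa az}\,m^*(az).$$

This function is smooth, positive and periodic, and $|h'|\le Cah$.

Since $\tau-2=\theta\kappa a$, the image of $h(\log x)x^{1-\tau}dx$ under $X=a\log x$ is $m^*dX$. Hence (2.4) implies (6.1) for some $k_0$. The same is true in the discrete case, because

$$n f_0(\{n\})=(1+o(1))\int_n^{n+1}h(\log x)x^{1-\tau}dx$$

and the length of $[n,n+1]$ in the variable $X$ tends to zero. Thus $f_0$ is $\eta$-adapted at all large indices.

*Proof of (i) and (iii).* By Lemma 5(a), the solution of (2.3) with $R=R_n^\pm$ is an $(n,\pm)$-solution. By Lemma 5(b), subsequences converge to weak solutions $f^\pm$ with datum $f_0$. These are classical, or carried by the integers, by Lemma 5(c).

The inequalities of Proposition 13 pass to the limit for every large $k$. With $\rho=e^{D/a}$ we have $x_k^{2-\tau}=\mu^k$ and $t_k=2L\Lambda^{-k}$. Hence these inequalities, evaluated at $t=2L$, are exactly (2.5).

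*Proof of (ii).* Fix a large $k$ with $t_k<t_0$, and a number $y\in[\frac1{50},\frac15]$. For $n\ge k$ and $0\le\beta\le1$, we solve the problem truncated at $R_n^+$ with datum

$$\big(\mathbf 1_{[1,R_n^-]}+\beta\,\mathbf 1_{(R_n^-,R_n^+]}\big)f_0 .$$

For $\beta=0$ this gives an $(n,-)$-solution, and for $\beta=1$ an $(n,+)$-solution. By Lemma 5(a), $S_k(2L)$ is continuous in $\beta$. Proposition 13 therefore provides $\beta_n$ for which $S_k(2L)=y$.

Letting $n\to\infty$ and using Lemma 5(b), (c), we obtain a solution with datum $f_0$ and $S_k(2L)=y$. Solutions with different values of $y$ differ at time $t_k$.

*Proof of (iv).* By (2.4), for large $r$,

$$r^{\lambda-1}\int(x-r)_+\,df_0\ge C^{-1}r^{(1-\theta)(\lambda-1)},$$

with $C$ independent of $r$. The right-hand side tends to infinity. By Lemma 6, the mass is not constant on any interval $[0,t]$. Since it is nonincreasing, (iv) follows. ∎
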